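\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ol}{\overline}

\title{Coefficient Growth in Linear Integer Arithmetic Revisited}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
We consider the cutting planes refutations that underlie conflict-driven solvers for linear integer arithmetic. Their coefficients can grow exponentially, and many solvers suppress this growth in favor of fast arithmetic. It is a long-standing question whether large coefficients can make refutations of Boolean problems shorter. De Rezende et al.\ have shown that they can when memory is restricted as well. In this paper we remove this restriction. We construct 5-CNF problems of size $n^{O(1)}$ that have refutations of polynomial length with $O(n)$-bit coefficients, whereas every refutation with coefficients of at most $n/40$ bits has length $2^{\Omega(n)}$. An exponential gap also holds for branch-and-cut with general disjunctions. The same argument yields an explicit function that has monotone real circuits of polynomial size but requires monotone Boolean circuits of exponential size.
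\end{abstract}

\section{Introduction}

Cutting planes have been studied along two research lines: (i)~as a method for solving integer programs~\cite{Gomory,Chvatal}, and (ii)~as a proof system whose refutations can be measured and bounded from below~\cite{CCT,BPR,Krajicek,Pudlak}. The two lines meet in conflict-driven solvers for linear integer arithmetic. CUTSAT by Jovanovi\'c and de Moura~\cite{JM} and its terminating extension CUTSAT++ by Bromberger, Sturm, and Weidenbach~\cite{BSW} explain conflicts among bounded variables by cutting planes. So do IntSat~\cite{IntSat} and pseudo-Boolean solvers such as RoundingSat~\cite{EN}.

A recurring concern in this area is the growth of coefficients. CUTSAT++ performs Cooper elimination lazily in order to escape, where possible, an exponential growth of formulas and coefficients. Coefficients also grow during conflict analysis, and implementations commonly round or discard constraints that leave the range of machine integers. This raises the question whether anything is lost in this way. More precisely, let $\mathrm{CP}^*$ denote cutting planes with coefficients of polynomial magnitude. Does every set of clauses with a short cutting planes refutation have a short $\mathrm{CP}^*$ refutation?

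Coefficients with polynomially many \emph{bits} are known to suffice, both for cutting planes~\cite{CCT,BC} and for branching on general disjunctions~\cite{DT}. For polynomial \emph{magnitude} the question has, to our knowledge, remained open; see~\cite{BN,dR}. The first lower bounds for $\mathrm{CP}^*$~\cite{BPR,Krajicek} were immediately extended to arbitrary coefficients~\cite{Pudlak}. Later techniques~\cite{HP,GGKS,Clique} also apply to both systems alike, so they cannot tell them apart.

The closest earlier result is due to de Rezende, Meir, Nordstr\"om, Pitassi, Robere, and Vinyals~\cite{dR}. Their problems have short cutting planes refutations that keep only constantly many inequalities in memory, while $\mathrm{CP}^*$ cannot achieve subexponential length and subpolynomial memory simultaneously. With enough memory, however, these problems are easy for $\mathrm{CP}^*$. The situation for monotone circuits is similar. Rosenbloom~\cite{Rosenbloom} separated monotone real from monotone Boolean circuits by a counting argument, and~\cite{dR} contains an explicit separation for formulas but not for circuits.

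Our contribution is an exponential separation in terms of length alone. We construct problems $C_n$, consisting of $n^{O(1)}$ clauses with at most five literals, that have cutting planes refutations of polynomial length with coefficients at most $2^{5n}$. Every refutation with coefficients at most $2^{n/40}$ has length at least $2^{n/50}$, even if it may use any sound inference with two premises. For these problems, the number of bits that short refutations need is thus determined up to a constant factor. Branch-and-cut does not compensate for small coefficients either. With cuts and branching directions of polynomial magnitude it needs trees of size $2^{\Omega(n/\log n)}$, even if all linear programs are solved exactly. Finally, the value of a finite game with binary weights separates monotone real from monotone Boolean circuits exponentially.

The basic idea is to carry the difference of two $n$-bit numbers along a hidden path. The difference is zero at the start and positive at the end. One inequality with large coefficients expresses that it is positive. A line with small coefficients can only record a fingerprint of the two numbers, and two different numbers with the same fingerprint allow us to turn a zero difference into a positive one unnoticed.

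Several ingredients are known. The path is modelled on the coloured polynomial local search principle~\cite{KST,Thapen}, and it is hidden by the index gadget~\cite{RM}. The lower bound uses the rectangle view of monotone circuits~\cite{Razborov,Sokolov}, the partition of~\cite{GPW}, the deletion of rows and columns of~\cite{GGKS}, and a variant of the full range lemma of~\cite{LMMPZ}. New are the problems themselves and the exchange argument of Section~\ref{sec:exchange}, which is the step that distinguishes small from large coefficients.

The paper is organized as follows. In Section~\ref{sec:motivation} we fix the calculi and discuss three examples in which large coefficients are of no use. They lead to the problems $C_n$ in Section~\ref{sec:paths}. Section~\ref{sec:upper} gives the short refutation (Theorem~\ref{thm:upper}). Section~\ref{sec:sep} contains the central lower bound (Theorem~\ref{thm:sep}), from which Section~\ref{sec:length} derives the three separations (Theorems~\ref{thm:cp}, \ref{thm:bb}, and~\ref{thm:circ}). We close with open questions.

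\section{Motivation}\label{sec:motivation}

All \emph{variables} range over $\{0,1\}$, and $\ol x$ abbreviates $1-x$. A \emph{problem} is a finite set of linear inequalities with integer coefficients that contains the \emph{bounds} $x\ge0$ and $\ol x\ge0$ for each of its variables. A clause is identified with the inequality stating that the sum of its literals is at least $1$. For a natural number $a$, the bit of weight $2^k$ is denoted by $a[k]$. A \emph{binary number} $A$ is a vector of variables $A[k]$, which we identify with $\sum_k2^kA[k]$. We write $[n]=\{1,\dots,n\}$, logarithms are to base~$2$, and $n$ is always sufficiently large.

The cutting planes calculus consists of two rules, where $p$ and $q$ are linear polynomials with integer coefficients:
\[
\begin{array}{l@{\qquad}l@{\qquad}l}
\textbf{Add} & p\ge b,\ \ q\ge c\ \Longrightarrow\ \lambda p+\mu q\ge\lambda b+\mu c & \textbf{if }\lambda,\mu\in\mathbb N,\\[1mm]
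\textbf{Divide} & d\,p\ge b\ \Longrightarrow\ p\ge\lceil b/d\rceil & \textbf{if }d\in\mathbb N,\ d\ge1.
\end{array}
\]
A \emph{derivation} from a problem $C$ is a sequence of inequalities, each of which belongs to $C$ or follows from earlier ones by a rule. It is a \emph{refutation} if it ends with $0\ge1$. Its \emph{length} is the number of inequalities. Its \emph{height} is the least $W\ge1$ that bounds the absolute values of all coefficients of variables.

Our lower bounds hold for two stronger calculi. A \emph{semantic refutation} may use the following rule, which covers Add, Divide, and saturation:
\[
\textbf{Infer}\qquad I,\ J\ \Longrightarrow\ K\qquad\textbf{if }I\wedge J\text{ implies }K\text{ for all 0/1 assignments.}
\]
A \emph{branching refutation}, also known as a stabbing planes refutation~\cite{SP}, is a binary tree. The two edges that leave an inner node carry integer inequalities $p\ge b$ and $-p\ge1-b$. At each leaf, the inequalities on the path together with $C$ have no real solution. The \emph{size} is the number of leaves, and the height refers to the inequalities on the edges. The Farkas multipliers at the leaves are not restricted.

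The following informal examples explain the design of our problems. None of the proofs depends on them. In each example there is a path whose nodes $v$ carry two binary numbers $A_v$ and $B_v$. Clauses state that $B_v-A_v$ is zero at the first node, does not change along the path, and is positive at the last node.

\begin{example}
Let the path be fixed. The obvious refutation derives $B_v-A_v\ge1$ for all nodes in backward order and has exponential height. However, we can also proceed forwards and derive $A_v[k]=B_v[k]$ for one bit after the other. Each of these facts involves two variables. Large coefficients save only memory here, as in~\cite{dR}.
\end{example}

An obvious response is to let variables choose the path, so that $A_v=B_v$ fails for nodes outside of it. Our second example shows that this is not enough.

\begin{example}
Suppose that further variables $R_v$ mark the nodes of the path, and that every marked node except the first has a marked predecessor. Then we derive $R_v\rightarrow A_v[k]=B_v[k]$ in forward order, again with small coefficients. Hence, membership in the path must not be expressible by a simple condition.
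\end{example}

The third example shows why two numbers per node are needed.

\begin{example}
Let all $A_v$ be $0$. Then $B_v-A_v\ge1$ is equivalent to the clause $\bigvee_kB_v[k]$, and the backward refutation can be carried out with clauses.
\end{example}

\section{Hidden Paths}\label{sec:paths}

We first describe our problems as a task for two players, Alice and Bob, and then translate the task into clauses. Let $m=n^{12}$ and $L=2n$. The set $V$ of \emph{nodes} consists of $n$ \emph{layers} with $n$ nodes each. One node $v_0$ of layer~$1$ is the \emph{source}, and the nodes of layer~$n$ are the \emph{terminals}. For a terminal $v$ let $N(v)=\{0,\dots,L-1\}$. For any other node let $N(v)$ be the next layer. A \emph{cell} is a pair $(v,j)\in V\times[m]$.

\begin{definition}\label{def:inputs}
An input $x\in\X$ of Alice assigns to every node $v$ a pair $x_v=(p_v,a_v)$ of a \emph{pointer} $p_v\in[m]$ and an integer \emph{label} $0\le a_v<2^n$. An input $y\in\Y$ of Bob assigns to every cell $(v,j)$, with $v$ in layer $i$, an integer \emph{label} $0\le b_{v,j}<(i+1)2^n$ and an \emph{exit} $e_{v,j}\in N(v)$.

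For $(x,y)\in\X\times\Y$ we write $b_v=b_{v,p_v}$ and $e_v=e_{v,p_v}$, and we call $\delta_v=b_v-a_v$ the \emph{gap} of $v$. The \emph{defects} of $(x,y)$ are
\begin{enumerate}
\item the source, if $\delta_{v_0}\ne0$,
\item each pair of nodes $(v,w)$ with $e_v=w$ and $\delta_v\ne\delta_w$,
\item each terminal $v$, unless $\delta_v>0$ and $e_v$ is the most significant position in which $a_v$ and $b_v$ differ.
\end{enumerate}
\end{definition}

Every pair $(x,y)$ has a defect on the path that starts at the source and follows the exits. Neither player knows this path. All labels have at most $L$ bits.

The problem $C_n$ states that there is no defect. It has variables $P_{v,j}$ for $p_v=j$, variables $E_{v,j,e}$ for $e_{v,j}=e$, and $L$-bit numbers $A_v$ and $B_{v,j}$ for the labels. For every non-terminal $v$, every $w\in N(v)$, and all $j,l\in[m]$, it has $(L+1)$-bit numbers $M_{v,w}$ and $M'_{v,j,w,l}$. Its clauses are the following, for all admissible indices.
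\begin{description}
\item[(C1)] $\bigvee_jP_{v,j}$ and $\bigvee_eE_{v,j,e}$. Each of these is split in the standard way into a chain of 3-clauses, whose sum is the original inequality.
\item[(C2)] Adders for $M_{v,w}+A_v=A_w+2^L$ and $M'_{v,j,w,l}+B_{v,j}=B_{w,l}+2^L$. The adder for $F+G=H+2^L$ has its own carry variables $c_k$. It consists of the clauses that exclude the violating assignments of
\[
F[k]+G[k]+c_k=H[k]+2c_{k+1}\qquad(0\le k\le L),
\]
where $G[L]=0$, $H[L]=1$, and $c_0=c_{L+1}=0$.
\item[(C3)] $P_{v_0,j}\wedge B_{v_0,j}[k]\rightarrow A_{v_0}[k]$.
\item[(C4)] $P_{v,j}\wedge E_{v,j,w}\wedge P_{w,l}\wedge M'_{v,j,w,l}[k]\rightarrow M_{v,w}[k]$.
\item[(C5)] For terminals $v$, three kinds of clauses stating that $P_{v,j}\wedge E_{v,j,k}$ implies $B_{v,j}[k]$, implies $\neg A_v[k]$, and implies $A_v[h]\rightarrow B_{v,j}[h]$ for $h>k$.
\end{description}
Thus $C_n$ is a 5-CNF with $N=\Theta(n^{28})$ variables and $O(N)$ clauses.

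Alice owns the variables of $P$, $A$, and $M$, together with their carries and chain variables. Bob owns the others. Each input determines values for its owner's variables that satisfy (C1) and (C2), and we fix such values.

\begin{lemma}\label{lem:defect}
Every clause in (C3)--(C5) has an associated source, pair, or terminal that is a defect of each $(x,y)$ violating the clause. No other inequality of $C_n$ is violated by any $(x,y)$.
\end{lemma}
\begin{proof}
A violated clause (C3) gives $p_{v_0}=j$ and $b_{v_0}\ne a_{v_0}$. A violated clause (C4) gives $p_v=j$, $e_v=w$, $p_w=l$, and $a_w-a_v\ne b_w-b_v$, that is, $\delta_v\ne\delta_w$. A violated clause (C5) gives $e_v=k$ and shows that $k$ is not a position where $b_v$ has a one, $a_v$ has a zero, and all higher bits agree. \qed
\end{proof}

\section{Case Distinction Revisited}\label{sec:upper}

The short refutation shows in backward order that all gaps are positive. At each node it distinguishes cases according to the exit and to the pointer of the next node. Case distinction is not a rule of the calculus. Its usual simulation raises a lower bound by one unit at a time, which would take exponentially many steps here. We avoid this by treating one bit after the other, as in the scaling technique of Eisenbrand and Schulz~\cite{ES}.

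A \emph{binary form} of order $K$ is a polynomial $J=\sum_{k=0}^K2^k(s_k-t_k)$, where each $s_k$ and $t_k$ is a literal or $0$, and no variable occurs twice.

\begin{lemma}\label{lem:cases}
Let $J$ be a binary form of order $K$, let $z_1,\dots,z_r$ be further variables, and let $H\ge1$ be an integer. From the bounds, $\sum_iz_i\ge1$, and the inequalities $J+H\ol z_i\ge1$ for $i\in[r]$, we can derive $J\ge1$ in length $O(r(K+1)^2)$ and height $O((H+r)2^K)$.
\end{lemma}
\begin{proof}
We first describe a \emph{unit step}. Suppose that we have $F\ge t-1$ and $F+H\ol z_i\ge t$ for all $i$. Adding $H-1$ times the former to the latter gives $HF+H\ol z_i\ge H(t-1)+1$, and Divide gives $F+\ol z_i\ge t$. We add these $r$ inequalities to $\sum_iz_i\ge1$ and obtain $rF+r\ge rt+1$. Now Divide gives $F\ge t$.

Let $J_k=\sum_{h\ge k}2^{h-k}(s_h-t_h)$, so that $J_0=J$ and $J_{K+1}=0$. We add the bounds $2^h(1-s_h+t_h)\ge0$ for $h<k$ and a multiple of $\ol z_i\ge0$ to $J+H\ol z_i\ge1$. After weakening the right side by one, this gives $2^kJ_k+2^kH\ol z_i\ge1-2^k$. Divide yields $J_k+H\ol z_i\ge0$.

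We now derive $J_k\ge0$ for $k=K,\dots,0$. Since $J_k=2J_{k+1}+s_k-t_k$, the inequality $J_{k+1}\ge0$ and the bounds give $J_k\ge-1$. A unit step with $t=0$ gives $J_k\ge0$. A last unit step with $F=J$ and $t=1$ gives $J\ge1$. \qed
\end{proof}

\begin{theorem}\label{thm:upper}
The problem $C_n$ has a refutation of length $n^{O(1)}$ and height at most $2^{5n}$.
\end{theorem}
\begin{proof}
Every integer inequality that holds for all 0/1 solutions of a problem is derivable from it~\cite{Chvatal}. Hence, both directions of each bit equation in (C2) have derivations of constant length and height. Adding them with weights $2^k$ gives both directions of the equations for $M_{v,w}$ and $M'_{v,j,w,l}$.

Let $H=2^{L+1}$. We derive
\[
J_{v,j}:=B_{v,j}-A_v+H\ol P_{v,j}\ \ge\ 1
\]
for all cells, from layer $n$ down to layer $1$. Note that $J_{v,j}$ is a binary form.

Let $v$ be a terminal, let $k\in N(v)$, and put $z=\ol P_{v,j}+\ol E_{v,j,k}$. The clauses (C5) read $B_{v,j}[k]+z\ge1$, $z-A_v[k]\ge0$, and $B_{v,j}[h]-A_v[h]+z\ge0$ for $h>k$. The bounds give $B_{v,j}[h]-A_v[h]\ge-1$ for $h<k$. Adding all of these with the weights of their bits, we obtain $B_{v,j}-A_v+2^Lz\ge1$, and therefore $J_{v,j}+2^L\ol E_{v,j,k}\ge1$. Lemma~\ref{lem:cases} yields $J_{v,j}\ge1$.

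Let $v$ be a non-terminal, let $w\in N(v)$ and $l\in[m]$, and put $z=\ol P_{v,j}+\ol E_{v,j,w}+\ol P_{w,l}$. Adding the clauses (C4) with weights $2^k$ gives $M_{v,w}-M'_{v,j,w,l}+(H-1)z\ge0$. With the two adder equations this becomes
\[
(B_{v,j}-A_v)-(B_{w,l}-A_w)+(H-1)z\ge0.
\]
We add $J_{w,l}\ge1$ and suitable multiples of bounds, and obtain
\[
J_{v,j}+2H\ol E_{v,j,w}+2H\ol P_{w,l}\ge1.
\]
Lemma~\ref{lem:cases}, applied to the binary form $J_{v,j}+2H\ol E_{v,j,w}$ and the variables $P_{w,l}$, removes the last term. A second application, with the variables $E_{v,j,w}$, yields $J_{v,j}\ge1$.

Finally, the clauses (C3) give $A_{v_0}-B_{v_0,j}+(2^L-1)\ol P_{v_0,j}\ge0$. We add $J_{v_0,j}\ge1$ and divide, which gives $-P_{v_0,j}\ge0$. The sum over all $j$ and (C1) give $0\ge1$. The length is polynomial, and the height is $O(2^{2L})\le2^{5n}$. \qed
\end{proof}

\section{Separators}\label{sec:sep}

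All our lower bounds follow from one statement about monotone circuits. A \emph{monotone circuit} consists of input gates, constants, and binary gates $\wedge$ and $\vee$. Its size is the number of all gates. The \emph{density} of a subset of $\X$ or $\Y$ is its probability under the uniform distribution.

\begin{definition}
A \emph{separator} is a monotone circuit with $k$ inputs, together with maps $\theta:\X\to\{0,1\}^k$ and $\theta':\Y\to\{0,1\}^k$, such that
\begin{enumerate}
\item the circuit accepts every $\theta(x)$ and rejects every $\theta'(y)$,
\item for each $i\in[k]$, all pairs $(x,y)$ with $\theta(x)_i=1$ and $\theta'(y)_i=0$ have a common defect.
\end{enumerate}
\end{definition}

We show that separators have exponential size. To this end, we walk from the output gate towards the inputs and maintain a description without defects of fewer than
\[
d=\lfloor n/(4\log m)\rfloor
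\]
nodes. At an input gate, this will contradict the second condition.

\subsection{Legal Configurations}

A \emph{configuration} on $I\subseteq V$ has two halves. \emph{Alice's half} consists of values $(p_v,a_v)$ for $v\in I$. \emph{Bob's half} consists of values $(b_v,e_v)$ for the cells $(v,p_v)$ with $v\in I$. All values lie in the ranges of Definition~\ref{def:inputs}. Every pair $(x,y)$ induces a configuration on $I$.

\begin{definition}\label{def:legal}
A configuration on $I$ is \emph{legal} if
\begin{enumerate}
\item distinct non-terminals in $I$ have distinct exits,
\item $\delta_v=\delta_w$ whenever $v,w\in I$ and $e_v=w$,
\item $\delta_v\ge0$ for all $v\in I$, and $\delta_{v_0}=0$ if $v_0\in I$,
\item for every terminal $v\in I$, we have $\delta_v>0$, and $e_v$ is the most significant position in which $a_v$ and $b_v$ differ.
\end{enumerate}
By the first condition, the exits partition $I$ into directed paths, called \emph{chains}. A legal configuration is \emph{normal} if all chains that do not contain the source have a positive gap.
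\end{definition}

A legal configuration has no defect among its nodes, and its restrictions are legal. Restrictions of normal configurations need not be normal, because the chain of the source may fall apart.

Next we define when two sets of inputs leave enough freedom outside of a configuration on $I$. A nonempty set $X\subseteq\X$ is \emph{spread} for the configuration if all its elements agree with Alice's half and
\begin{equation}\label{eq:spread}
\Pr_{x\in X}[x_T=z]\le\bigl(m^{-1/2}2^{-n}\bigr)^{|T|}\qquad\text{for all }T\subseteq V\setminus I\text{ and all }z.
\end{equation}
A set $Y\subseteq\Y$ is \emph{thick} for the configuration if all its elements agree with Bob's half, and it contains at least a fraction $2^{-n}$ of the inputs that do so.

The following lemma extends a normal configuration to further nodes, even if the choice of these nodes depends on Alice's input.

\begin{lemma}\label{lem:extend}
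Let $X$ be spread and $Y$ be thick for a normal configuration on $I$, where $|I|<d$. For each $x\in X$ let $J(x)\subseteq V\setminus I$ have fewer than $2d$ elements. Then some $(x,y)\in X\times Y$ induces a legal configuration on $I\cup J(x)$.
\end{lemma}
\begin{proof}
We first prescribe a gap $\delta_v$ for every $v\notin I$, independently of $x$. If $v$ is the exit of some $w\in I$, then $w$ is unique and we put $\delta_v=\delta_w$. If $v=v_0$, we put $\delta_v=0$. Otherwise we put $\delta_v=1$. Terminals receive a positive gap, because the chain of the source ends before layer $d\le n-1$.

For $x\in X$ and $v\in J(x)$, we now specify a \emph{required value} of the cell $(v,p_v)$. Its label is $a_v+\delta_v$. This label is in range: if $v$ lies in layer $i$ and inherits its gap from $w$, th$\delta_v\le b_w<i2^n$, and otherwise $\delta_v\le1$. For a terminal, the exit is the position demanded by Definition~\ref{def:legal}. For the other nodes of $J(x)$ we choose distinct exits that lie outside $I\cup J(x)$ and differ from the exits of $I$. This is possible since $6d<n$. If $y\in Y$ has all values required by $x$, then $(x,y)$ induces a legal configuration on $I\cup J(x)$.

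Let $y$ be uniform among all inputs that agree with Bob's half. As $Y$ is thick, it suffices to show that with probability greater than $1-2^{-n}$, there is an $x\in X$ whose required values all occur in $y$.

We color the cells independently and uniformly with $n$ colors. Let $\sigma_v\le4n^22^n$ be the number of possible values of a cell of $v$. For a color $g$ put
\[
Z_g=\Ex_{x\in X}\prod_{v\in J(x)}n\sigma_v\cdot\mathbf 1\bigl[(v,p_v)\text{ has color }g\text{ and the value required by }x\bigr].
\]
Over the choice of the coloring and of $y$ we have $\Ex Z_g=1$. Consider the expected product of the terms of two inputs $x$ and $x'$. It is zero if they require different values of the same cell. Otherwise it is the product of the numbers $n\sigma_v$ over their common cells. In the latter case $x_v=x'_v$ for each common cell, because the required label determines $a_v$. With~\eqref{eq:spread} we obtain
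\begin{align*}
\Ex Z_g^2&\le\Ex_{x,x'\in X}\,(1+4n^32^n)^{|\{v\notin I\,:\,x_v=x'_v\}|}
=\sum_{T\subseteq V\setminus I}(4n^32^n)^{|T|}\Pr[x_T=x'_T]\\
&\le(1+4n^3m^{-1/2})^{n^2}\le e^{4/n}\le10/9.
\end{align*}
By the Cauchy--Schwarz inequality, $\Pr[Z_g=0]\le1/10$. Hence, there is a coloring for which the average of $\Pr_y[Z_g=0]$ over all colors is at most $1/10$. For this coloring, the $n$ events $Z_g=0$ depend on disjoint sets of cells. By independence and the AM--GM inequality, they all occur with probability at most $10^{-n}<2^{-n}$. \qed
\end{proof}

\subsection{Exchanging Labels}\label{sec:exchange}

It remains to restore normality when the chain of the source falls apart. The detached nodes have gap zero, and we have to make their gaps positive while all other chains stay legal. For this purpose we combine Alice's half of one configuration with Bob's half of another.

Consider a legal configuration on $I$ that is not normal. Let $K\ne\emptyset$ be the union of its chains of gap zero that do not contain the source. The first node $u$ of $K$, in some fixed order of $V$, is the \emph{anchor}. The \emph{level} of a chain with last node $w$ is the most significant position in which $a_w$ and $b_w$ differ, or $-1$ if they are equal. The \emph{type} of the configuration consists of $I$, the pointers, the exits, and the levels. It determines the chains, $K$, and $u$. Each node contributes one of at most $n^2\cdot m\cdot 2n\cdot(2n+1)$ possibilities, so there are at most $m^{2d}$ types with $|I|<d$.

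For a given type, the \emph{trace} of a vector $(c_v)_{v\in I}$ of labels consists of
\begin{itemize}
\item the differences $c_v-c_u$ for $v\in K$, and
\item for every chain outside $K$ with last node $w$, the differences $c_v-c_w$ for its nodes $v$, and the bits of $c_w$ in the positions above its level.
\end{itemize}
Gaps are constant on each chain and zero on $K$. Therefore, Alice's and Bob's labels have the same trace, which we call the trace of the configuration.

\begin{lemma}\label{lem:exchange}
Let $\gamma$ and $\gamma'$ be legal configurations that are not normal and have the same type and the same trace. Suppose that their labels at the anchor satisfy $a_u<a'_u$. Then Alice's half of $\gamma$ and Bob's half of $\gamma'$ form a normal configuration.
\end{lemma}
\begin{proof}
Pointers, exits, and chains are the same as in $\gamma$. The vectors $(a_v)$ and $(b'_v)$ have the same trace. Thus the new gap $b'_v-a_v$ is constant on $K$ and on every chain outside $K$. On $K$ it equals $b'_u-a_u=a'_u-a_u>0$. Moreover, $K$ contains no terminal, since $\gamma$ is legal.

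Consider a chain outside $K$ with last node $w$ and level $k$. If $k=-1$, then it is the chain of the source, and $a_w=b'_w$. Otherwise, $a_w$ and $b'_w$ agree above position $k$, and $a_w[k]=0$ and $b'_w[k]=1$. The new gap is then positive and the level is unchanged. If the chain contains a terminal, then this terminal is $w$, and its exit is still correct. \qed
\end{proof}

Let $\Gamma$ be a set of legal configurations, each on fewer than $d$ nodes. We call $\gamma\in\Gamma$ \emph{lonely} in $\Gamma$ if it is not normal and all members of $\Gamma$ with the same type and trace have the same label $a_u$ at the anchor. Lemma~\ref{lem:exchange} applies to every member of $\Gamma$ that is neither normal nor lonely. The lonely ones concern only few of Alice's inputs.

\begin{lemma}\label{lem:lonely}
The set of all $x\in\X$ that agree with Alice's half of some lonely configuration in $\Gamma$ has density at most $2^{-n/4}$.
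\end{lemma}
\begin{proof}
Fix a type, and fix the labels $a_v$ for all $v\notin K$. The trace then depends only on the differences $a_v-a_u$ for $v\in K$, which take at most $2^{(n+1)(|K|-1)}$ joint values. For each trace, at most one value of $a_u$ belongs to a lonely configuration. Hence, at most a fraction $2^{(n+1)(|K|-1)-n|K|}\le2^{d-n}$ of the labelings of $K$ is affected. Summing over all types gives $m^{2d}2^{d-n}\le2^{n/2+n/4-n}$. \qed
\end{proof}

\subsection{Proof for the Lower Bound}

We now combine the two operations. A preprocessing phase deletes, for each gate, the few inputs for which extension or exchange might fail. Afterwards, the walk through the circuit can always be continued.

\begin{theorem}\label{thm:sep}
Every separator has size greater than $2^{n/10}$.
\end{theorem}
\begin{proof}
Assume that a separator has gates $g_1,\dots,g_Z$ in topological order, where $g_Z$ is the output and $Z\le2^{n/10}$. Let $R_i$ be the set of pairs $(x,y)$ such that $g_i$ evaluates to $1$ on $\theta(x)$ and to $0$ on $\theta'(y)$. It is a product of a set of \emph{rows} $x$ and a set of \emph{columns} $y$. We have $R_Z=\X\times\Y$. For a constant, $R_i$ is empty. For an input gate, all pairs in $R_i$ have a common defect. For a gate $\wedge$ or $\vee$ with arguments $g_j$ and $g_k$, we have $R_i\subseteq R_j\cup R_k$.

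\smallskip\noindent\emph{Preprocessing.}
For $i=1,\dots,Z$, let $X_i$ and $Y_i$ be the rows and columns of $R_i$ that have not been deleted in earlier rounds. Round $i$ has three steps.

(1) We partition $X_i$. As long as the remainder $X$ has density greater than $m^{-d/2}$, we choose an inclusion-maximal $I\subseteq V$ for which some $z$ satisfies
\[
\Pr_{x\in X}[x_I=z]\ge\bigl(m^{-1/2}2^{-n}\bigr)^{|I|}.
\]
We split off $\{x\in X:x_I=z\}$ as a \emph{part} with \emph{description} $(I,z)$. By maximality, the part satisfies~\eqref{eq:spread}. Its density is at most $(m2^n)^{-|I|}$, so $X$ has density at most $m^{-|I|/2}$, which implies $|I|<d$. The final remainder is deleted.

(2) For every $I$ with $|I|<d$ and every choice of pointers on $I$, we partition $Y_i$ into \emph{classes} according to the values of the cells $(v,p_v)$ with $v\in I$. We delete the columns of each class that is not thick. All classes are formed from the same set $Y_i$. There are at most $m^{2d}\le2^{n/2}$ choices of $I$ and the pointers, so the deleted columns have density at most $2^{-n/2}$.

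(3) Let $\Gamma_i$ be the set of legal configurations such that Alice's half is the description of a part from step~(1), and the class from step~(2) that belongs to Bob's half is thick. We delete all rows that agree with Alice's half of a lonely configuration in $\Gamma_i$. The set $\Gamma_i$, the parts, and the classes are not updated after deletions.

Since $m^{-d/2}\le n^62^{-n/8}$, Lemma~\ref{lem:lonely} shows that the rows deleted in all rounds have density at most $Z(n^62^{-n/8}+2^{-n/4})\le1/2$. The deleted columns have density at most $Z2^{-n/2}\le1/2$.

\smallskip\noindent\emph{Claim.}
Suppose that $(x,y)\in R_j$ and that neither $x$ nor $y$ is deleted in rounds $1,\dots,j$. Then $x$ lies in a part of round $j$, say with description $(I,z)$. If $(x,y)$ induces a legal configuration on $I$, then $\Gamma_j$ contains a normal configuration.

Indeed, $x$ lies in a part because it survives step~(1). The induced configuration $\gamma$ belongs to $\Gamma_j$ because $y$ survives step~(2), and it is not lonely because $x$ survives step~(3). If $\gamma$ is not normal, then some $\gamma'\in\Gamma_j$ has the same type and trace but a different label at the anchor. By Lemma~\ref{lem:exchange}, Alice's half of one of them and Bob's half of the other form a normal configuration. Since $\gamma$ and $\gamma'$ have the same pointers, this configuration belongs to $\Gamma_j$. This proves the claim.

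\smallskip\noindent\emph{The walk.}
The rows that are never deleted have density at least $1/2$, so they are spread for the empty configuration. The columns that are never deleted are thick for it. We apply Lemma~\ref{lem:extend}, where $J(x)$ is the node set in the description of the part of round $Z$ that contains $x$. By the claim, $\Gamma_Z$ contains a normal configuration.

Let $i$ be minimal such that $\Gamma_i$ contains a normal configuration, say on $I$. Its part $X$ is spread and its class $Y$ is thick. Moreover, $\emptyset\ne X\times Y\subseteq R_i$, and no element of $X$ or $Y$ is deleted before round $i$. In particular, $g_i$ is not a constant.

Suppose that $g_i$ is an input gate. Let $J(x)$ consist of those nodes of the common defect that are not in $I$. By Lemma~\ref{lem:extend}, some pair in $R_i$ does not have this defect, a contradiction.

Hence, $g_i$ has two arguments $g_j$ and $g_k$. For $x\in X$, let $J(x)$ consist of the nodes outside $I$ that occur in the description of a part of round $j$ or $k$ containing $x$. Then $|J(x)|<2d$. By Lemma~\ref{lem:extend}, some $(x,y)\in X\times Y$ induces a legal configuration on $I\cup J(x)$. This pair lies in $R_j$ or $R_k$, say in $R_j$. Restrictions of legal configurations are legal, so the claim shows that $\Gamma_j$ contains a normal configuration. This contradicts the minimality of $i$. \qed
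\end{proof}

\section{Length and Height}\label{sec:length}

We now turn refutations of small height into small separators. Fix a height $W$ and put $R=2WN+2$ and $r=2R+1$. For an integer $s$, let $U(s)$ be the vector of $r$ bits, indexed by $\tau\in\{-R,\dots,R\}$, whose bit $\tau$ is $1$ if and only if $\tau\ge s$. We write each inequality $q$ as $\alpha_q+\beta_q\ge c_q$, where $\alpha_q$ is a linear form in Alice's variables and $\beta_q$ is a linear form in Bob's. \emph{Alice's code} for $q$ is $U(\alpha_q)$, and \emph{Bob's code} is $U(c_q-\beta_q)$.

If bit $\tau$ is $1$ in Alice's code and $0$ in Bob's, then $\alpha_q\le\tau<c_q-\beta_q$, so $q$ is violated. By Lemma~\ref{lem:defect}, a monotone circuit is therefore a separator if it reads the codes for all $q\in C_n$, always accepts Alice's codes, and always rejects Bob's.

\subsection{Proof for Cutting Planes}

The first construction is the usual interpolation for small coefficients~\cite{BPR,Krajicek,HP}.

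\begin{theorem}\label{thm:cp}
Every semantic refutation of $C_n$ of length $S$ and height $W$ satisfies $SW^3\ge2^{n/10}/n^{O(1)}$. In particular, $W\le2^{n/40}$ implies $S\ge2^{n/50}$.
\end{theorem}
\begin{proof}
For every line $q$ we construct a vector $\eta_q$ of $r$ gates. On Alice's codes it satisfies $\eta_q\ge U(\alpha_q)$, and on Bob's codes it satisfies $\eta_q\le U(c_q-\beta_q)$, where both comparisons are bitwise. For $q\in C_n$ we take the inputs. If $q$ is inferred from $q'$ and $q''$, we put
\[
\eta_{q,\tau}=\bigvee_{\xi\,:\,\alpha_q(\xi)\le\tau}\eta_{q',\alpha_{q'}(\xi)}\wedge\eta_{q'',\alpha_{q''}(\xi)},
\]
where $\xi$ ranges over the 0/1 assignments to Alice's variables. There are at most $r^2$ distinct terms.

If Alice's assignment satisfies $\alpha_q\le\tau$, then its own term is $1$. Suppose that Bob's assignment satisfies $\tau<c_q-\beta_q$. Then each $\xi$ in the disjunction, combined with Bob's assignment, violates $q$ and hence one of the premises, say $q'$. This means $\alpha_{q'}(\xi)<c_{q'}-\beta_{q'}$, so the term of $\xi$ is $0$. Thus $\eta_q$ has both properties.

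For the last line $0\ge1$, the gate with $\tau=0$ accepts Alice's codes and rejects Bob's. We obtain a separator of size $O(Sr^3+Nr)$, and Theorem~\ref{thm:sep} applies. \qed
\end{proof}

Together with Theorem~\ref{thm:upper}, this shows that $\mathrm{CP}^*$ does not simulate cutting planes, not even quasi-polynomially.

The theorem also applies to CUTSAT++~\cite{BSW}. In $C_n$ all variables are guarded, and there are no divisibility constraints. New inequalities therefore arise only in the functions \emph{resolve} and \emph{tight}, and each of their steps is an instance of Infer. Consequently, every complete run on $C_n$ computes $2^{\Omega(n)}$ inequalities, or it computes a coefficient with $\Omega(n)$ bits.

\subsection{Proof for Branch-and-Cut}

A refutation of length $S$ yields a branching refutation of size at most $S+1$ and the same height~\cite{SP}. We branch on one derived line after the other, and the negation of each line contradicts its premises over the reals. By Theorem~\ref{thm:upper}, $C_n$ thus has branching refutations of polynomial size and height at most $2^{5n}$.

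For the lower bound, we use a Boolean version of the interpolation by Gl\"aser and Pfetsch~\cite{GP}. As in~\cite{Fleming}, only the smaller subtree of a node is repeated. We also need a theorem of Beimel and Weinreb~\cite{BW}: every function $[\sum_{i=1}^kw_iz_i\ge t]$ with weights $w_i\ge0$ has a monotone circuit of size $k^{O(1)}$, regardless of the magnitude of the weights.

\begin{theorem}\label{thm:bb}
Every branching refutation of $C_n$ of size $S$ and height $W$ satisfies $(1+\log S)\log(WN)=\Omega(n)$. In particular, $W=n^{O(1)}$ implies $S\ge2^{\Omega(n/\log n)}$.
\end{theorem}
\begin{proof}
We may assume $|c_q|\le WN+1$ for all inequalities $q$ on the edges. Otherwise, one side of the branching follows from the bounds, and the node can be replaced by the subtree of that side. Hence, all arguments of $U$ in the codes lie between $-R$ and $R$, where $U(s)$ has exactly $R+1-s$ ones.

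For every node $\nu$ of the tree we construct a monotone circuit $f_\nu$. It reads the codes for $C_n$ and for the inequalities on the path to $\nu$, accepts Alice's codes, and rejects Bob's. At the root, this is a separator.

Let $\nu$ be a leaf. By Farkas' lemma there are $\lambda_q\ge0$ with $\sum_q\lambda_q\alpha_q=0$, $\sum_q\lambda_q\beta_q=0$, and $\sum_q\lambda_qc_q>0$. Give each bit of the code for $q$ the weight $\lambda_q$. Alice's codes then have total weight $(R+1)\sum_q\lambda_q$, and the weight of Bob's codes is smaller by $\sum_q\lambda_qc_q$. By~\cite{BW}, there is a suitable circuit $f_\nu$ of size at most $Q=(WNS)^{O(1)}$.

Let $\nu$ be an inner node whose edges carry $\alpha+\beta\ge c$ and $-\alpha-\beta\ge1-c$. Let $f^+$ and $f^-$ be the circuits of the children. By symmetry, we assume that the subtree of $f^+$ has at most as many leaves as the other one. Writing $z$ for the inputs of $f_\nu$, we put
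\[
\eta_\tau=f^+\bigl(z,U(-\tau)\bigr)\quad(-R\le\tau\le R),\qquad f_\nu(z)=f^-(z,\eta).
\]
By monotonicity, $\eta_\tau$ is nondecreasing in $\tau$. For Alice we have $\eta_{-\alpha}=1$. Hence $\eta\ge U(-\alpha)$, which is her code for the second edge, and $f_\nu$ accepts. For Bob we have $\eta_{\beta-c}=0$. Hence $\eta\le U(1-c+\beta)$, which is his code for the second edge, and $f_\nu$ rejects.

The circuit $f_\nu$ consists of $r$ copies of $f^+$ and one copy of $f^-$. Let $2^\kappa=r+1$. Then $rs_1^\kappa+s_2^\kappa\le(s_1+s_2)^\kappa$ whenever $s_1\le s_2$. By induction, a subtree with $s$ leaves yields a circuit of size at most $Qs^\kappa$. Theorem~\ref{thm:sep} gives $QS^\kappa>2^{n/10}$, and we take logarithms. \qed
\end{proof}

\subsection{Proof for Monotone Circuits}

A \emph{monotone real circuit}~\cite{Pudlak} may use arbitrary nondecreasing real functions of at most two arguments as gates. We consider the following game between two players, Max and Min.
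\begin{enumerate}
\item Max starts by moving to a cell $(v_0,j)$.
\item At a cell $(v,j)$ of a non-terminal, Min chooses $w\in N(v)$, and then Max moves to a cell $(w,l)$.
\item At a cell $(v,j)$ of a terminal, Min chooses $k\in N(v)$, and the game ends.
\end{enumerate}
Each \emph{move} $j$ of the first kind, $(v,j,w,l)$ of the second kind, and $(v,j,k)$ of the third kind has an $(L+1)$-bit weight. The function $G_n$ takes the bits of all weights as its $O(n^{28})$ inputs. Its value is $1$ if and only if Max can force a total weight greater than $n2^L$.

\begin{theorem}\label{thm:circ}
The function $G_n$ is computable in polynomial time and has monotone real circuits of size $n^{O(1)}$. Every monotone Boolean circuit for $G_n$ has size greater than $2^{n/10}$.
\end{theorem}
\begin{proof}
Backward induction computes the value of the game with polynomially many additions, maxima, and minima. These operations are monotone, as are the evaluation of the weights from their bits and the final comparison. This gives both upper bounds. For the lower bound, we turn a monotone circuit for $G_n$ into a separator.

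Alice gives the move $p_{v_0}$ the weight $2^L-a_{v_0}$, and each move $(v,p_v,w,p_w)$ the weight $2^L+a_v-a_w$. For a move $(v,p_v,k)$ with $a_v[k]=0$, she takes $a_v$, sets bit $k$, and clears all lower bits. If $a_v[k]=1$, she takes $2^{L+1}-1$. In both cases the weight exceeds $a_v$. All other moves have weight $0$. If Max follows her pointers, the labels telescope and the total weight exceeds $n2^L$.

Bob gives each move $j$ the weight $2^L-b_{v_0,j}$, and each move $(v,j,w,l)$ with $w=e_{v,j}$ the weight $2^L+b_{v,j}-b_{w,l}$. For a move $(v,j,k)$ with $k=e_{v,j}$, he takes $b_{v,j}$ and clears all bits below $k$. All other moves have weight $2^{L+1}-1$. If Min follows his exits, the total weight is at most $n2^L$.

Consider a bit that is $1$ for Alice and $0$ for Bob. Its move must agree with Alice's pointers and with Bob's exits, and its two weights differ. For a move of the first kind this means $\delta_{v_0}\ne0$. For the second kind it means $e_v=w$ and $\delta_v\ne\delta_w$. For the third kind, $v$ is a defect, since otherwise the two weights would be equal. In each case the defect depends only on the move, and Theorem~\ref{thm:sep} applies. \qed
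\end{proof}

\section{Conclusion and Future Work}

Our starting point was the growth of coefficients in conflict-driven solvers such as CUTSAT++. We have shown that this growth cannot always be avoided, even if all variables are Boolean and the input consists of short clauses. For the problems $C_n$, limiting the coefficients to a small constant fraction of $n$ bits turns polynomial refutations into exponential ones.

Our results concern the existence of refutations. We have not shown that CUTSAT++ with exact arithmetic can find the refutation of Theorem~\ref{thm:upper}, and it would be interesting to know whether its conflict analysis can carry out the case distinctions of Lemma~\ref{lem:cases}. The lower bounds do not cover calculi that introduce new variables or learn arbitrary disjunctions of inequalities.

Finally, we point out two quantitative questions. In terms of the number $N$ of variables, our bound is only $2^{\Omega(N^{1/28})}$, and we have made no attempt to optimize the exponent. For branching refutations, Theorem~\ref{thm:bb} bounds the product of $\log S$ and $\log W$, whereas Theorem~\ref{thm:cp} bounds their sum. We do not know whether branching really admits such a trade-off.

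\end{document}
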